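\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\def\A{{\cal A}}
\def\B{{\cal B}}
\def\E{{\cal E}}
\def\N{{\cal N}}
\def\V{{\cal V}}
\def\cO{{\cal O}}
\def\bA{{\mathbb A}}
\def\bC{{\mathbb C}}
\def\bZ{{\mathbb Z}}
\def\bP{{\mathbb P}}
\def\gl{{\mathfrak{gl}}}
\def\fn{{\mathfrak n}}
\def\fp{{\mathfrak p}}
\def\fm{{\mathfrak m}}
\def\Res{\mathop{\mathrm{Res}}\nolimits}
\def\tr{\mathop{\mathrm{tr}}\nolimits}
\def\Tr{\mathop{\mathrm{Tr}}\nolimits}
\def\End{\mathop{\mathrm{End}}\nolimits}
\def\mon{{\mathrm{mon}}}

\begin{document}

\begin{titlepage}
\vspace*{0.5cm}
\begin{center}
{\large\bf Symplectic nature of the Riemann--Hilbert correspondence\\[2mm]
for irregular $q$-difference and elliptic difference equations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{2cm}

\begin{abstract}
A symplectic form is attached to the deformations, at fixed local type, of any
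linear difference equation on a compact Riemann surface with an invariant
meromorphic differential. It is given by the Cayley transform of the difference
operator acting on a self-dual Lie algebra of ad\`eles. For every rational
$q$-difference system with $0<|q|<1$, the Riemann--Hilbert--Birkhoff map is
proved to identify this form with an explicit form on the monodromy data.
The rank, the slopes and the resonances are arbitrary, so this is the
$q$-analogue of Boalch's theorem on irregular connections. The $q$-Stokes data
acquire the Feigin--Odesskii bracket. For non-resonant systems with integer
slopes, the trigonometric Sklyanin bracket is carried into a quadratic bracket
governed by Felder's elliptic dynamical $r$-matrix. The Riemann--Hilbert
correspondence for difference equations with elliptic coefficients is shown
to be anti-symplectic, again for arbitrary rank and singularities.
\end{abstract}
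\end{titlepage}

\section{Introduction}

The monodromy map of linear differential equations is a transcendental map
between two spaces with algebraic symplectic structures, and it respects these
structures. For Fuchsian systems see \cite{Hit}. The extension to irregular
singularities is due to Boalch, who also showed that the Stokes matrices at a
pole of order two form a dual Poisson--Lie group \cite{Boa}.

This paper establishes the corresponding results for irregular $q$-difference
equations and for elliptic difference equations. We first recall what is known
about the system
\begin{equation}
Y(qz)=A(z)Y(z),\qquad A\in GL_n(\bC(z)),\quad 0<|q|<1 .
\label{1.1}\end{equation}
If it is Fuchsian at $0$ and $\infty$, its monodromy is Birkhoff's connection
matrix \cite{Bir}. In general its Newton polygons have several rational slopes
and a $q$-Stokes phenomenon occurs. The local classification was obtained by
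van der Put and Reversat \cite{PR} and by Ramis, Sauloy and Zhang \cite{RSZ}.
The global correspondence, in terms of filtered sheaves on the elliptic curve
$\bC^*/q^\bZ$, is due to Kontsevich and Soibelman (see section 1.5 of
\cite{Moc}). Spaces of coefficient matrices carry Poisson structures of
Sklyanin type \cite{Skl,KP,HM}, and Rains studied the Poisson geometry of moduli
spaces of difference equations by means of noncommutative surfaces \cite{Rai}.
The geometry of the monodromy spaces has been examined mainly in rank two,
notably for $q$-Painlev\'e VI \cite{ORS,JMR}. Recently Lin, Tang and Xu
\cite{LTX}, working with coefficient matrices of degree one, posed the problem
of finding the $q$-analogue of Boalch's results. They asked whether the
$q$-monodromy space has a Poisson structure associated with an elliptic
$r$-matrix for which the monodromy map is Poisson. For equations with elliptic
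coefficients, the monodromy was constructed by Krichever \cite{Kri} and
Rains \cite{Rai}. To our knowledge, its compatibility with symplectic structures
has not been proved either.

Our approach comes from the work of Feh\'er and Pusztai \cite{FP}, which builds
on \cite{EV}. On the subspaces of nonzero grade of a graded self-dual Lie
algebra, their dynamical $r$-matrix is
\begin{equation}
\frac12\coth\Bigl(\frac12\,\mathrm{ad}\,\kappa\Bigr)=\frac12\,\frac{T+1}{T-1},
\qquad T=e^{\mathrm{ad}\,\kappa}.
\label{1.2}\end{equation}
For an affine Lie algebra and $\kappa=\omega+kd$, where $d$ is the derivation,
$T$ acts on loops by $(T\xi)(z)=e^{\omega}\xi(e^kz)e^{-\omega}$. Thus
(\ref{1.2}) is the Cayley transform of a $q$-difference operator with constant
coefficients, and its kernel is an elliptic $r$-matrix. We apply the same
formula to
\begin{equation}
(T\xi)(z)=A(z)^{-1}\xi(qz)A(z),
\end{equation}
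acting on the self-dual Lie algebra of matrix-valued ad\`eles. The rational
elements on which (\ref{1.2}) makes sense turn out to be the deformations of
(\ref{1.1}) that preserve all local invariants, and on these (\ref{1.2}) defines
a symplectic form. This is theorem 1 in section 2.

The first main result is theorem 3 in section 3. It identifies this form, for an
arbitrary system (\ref{1.1}), with a form defined entirely on the elliptic
curve. Proposition 4 deduces that the $q$-Stokes data carry the
Feigin--Odesskii bracket, which therefore takes the place of the dual
Poisson--Lie group. Proposition 5 gives the bracket of the connection matrix of
an irregular system in terms of Felder's $r$-matrix \cite{Fel}, and answers the
question of \cite{LTX} for gauge invariant functions. The second main result is
theorem 6 in section 4, on elliptic difference equations. Some local analysis is
deferred to an appendix.

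Several ingredients have precedents. The Cayley two-form and its relation to the
Cartan three-form are familiar from conjugacy classes \cite{GHJW,AMM}. Its use
on locally trivial global classes imitates the Cassels--Tate pairing of
arithmetic. Residue formulas for symplectic forms go back to \cite{KP}.
The existence of a symplectic structure on the monodromy side is suggested by
\cite{FO,Saf}, and the passage from trigonometric to elliptic $R$-matrices
through connection matrices is known for the quantum KZ equations \cite{FR}.

\section{The Cayley form on a self-dual Lie algebra of ad\`eles}

Let $X$ be a compact Riemann surface with function field $K$. We fix an
automorphism of $X$ and a nonzero meromorphic differential $\theta$ that it
preserves, and write $\sigma$ for the pull-back by this automorphism.
For $z\in X$ let $K_z$ be the field of formal Laurent series at $z$, and
$O_z\subset K_z$ the ring of {\em regular} (Taylor) series. The ring $\bA$ of
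ad\`eles consists of the families $(f_z)_{z\in X}$, $f_z\in K_z$, that are
regular at all but finitely many points. Put
\begin{equation}
\A=\gl_n(\bA),\qquad \V=\gl_n(K),\qquad
\langle\alpha,\beta\rangle=\sum_{z\in X}\Res_z\,(\alpha,\beta)\,\theta ,
\end{equation}
where $(\alpha,\beta):=\tr(\alpha\beta)$. The residue theorem and Serre duality
say that $\langle\V,\V\rangle=0$ and that the pairing induces an
isomorphism\footnote{By chapter II of \cite{Ser}, $\bA/(K+\bA(\mathfrak d))$ is
dual to the finite-dimensional space of differentials with divisor
$\geq\mathfrak d$. One passes to the inverse limit over the divisors
$\mathfrak d$. The space $\bA/K$ is complete because it contains
$\bA(\mathfrak d)$ with finite codimension if $\deg\mathfrak d<0$.}
\begin{equation}
\A/\V\;\simeq\;\mathrm{Hom}_\bC(\V,\bC).
\label{dual}\end{equation}

Consider the equation $\sigma Y=AY$ with $A\in GL_n(K)$. Two such equations are
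{\em gauge equivalent} if their matrices are related by
$A\mapsto\sigma(h)Ah^{-1}$ with $h\in GL_n(K)$. They have the same
{\em local type} if this holds with $h\in GL_n(\bA)$. The latter notion is the
usual one. At a fixed point of $\sigma$ it means formal equivalence. On an
infinite orbit it means that for large $N$ the products
$\sigma^N(A)\cdots\sigma^{-N}(A)$ of the two equations have the same elementary
divisors at a chosen point of the orbit.

The operators
\begin{equation}
T\alpha=A^{-1}\sigma(\alpha)A,\qquad D=T-1
\end{equation}
preserve $\V$, and $(T\alpha,T\beta)=\sigma(\alpha,\beta)$, so $T$ is an
isometry of $\A$. Over the dual numbers, $\varepsilon^2=0$, the element
$h=1+\varepsilon\alpha$ transforms $A$ into $A(1+\varepsilon D\alpha)$.
Hence the first order deformations $A(1+\varepsilon u)$ of fixed local type, and
their gauge classes, form the spaces
\begin{equation}
Z_A=\V\cap D\A,\qquad H_A=Z_A/D\V .
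\end{equation}
For $u=D\alpha$ and $u'=D\alpha'$ in $Z_A$, formula (\ref{1.2}) suggests the
definition
\begin{equation}
\Omega_A(u,u'):=\langle\tfrac12(T+1)\alpha,\,u'\rangle=\langle\alpha,u'\rangle .
\label{Om}\end{equation}
The second equality holds because $\langle u,u'\rangle=0$.

By a {\em family of fixed local type} we mean rational matrices
$A_s=\sigma(h_s)Ah_s^{-1}$, where the Laurent coefficients of $h_s^{\pm1}$ are
holomorphic in the parameters $s$ and the poles are bounded by a fixed divisor.
We also admit formal families, with $h\in GL_n(\bA[[s]])$ and
$A_s\in GL_n(K[[s]])$. These allow apparent singularities to move.

\bigskip\noindent
{\bf Theorem 1.} {\em The space $H_A$ is finite dimensional, and (\ref{Om})
defines a nondegenerate antisymmetric form on it. This form is invariant under
gauge transformations and yields a closed two-form on every family of fixed
local type.}

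\bigskip\noindent
{\bf Proof.} Expanding $\langle T\alpha,T\alpha'\rangle=\langle\alpha,\alpha'\rangle$
gives $\langle\alpha,u'\rangle=-\langle\alpha',u\rangle$. So $\Omega_A$ is
antisymmetric and does not depend on the choice of $\alpha$. It vanishes if
$\alpha\in\V$, and thus descends to $H_A$. A gauge transformation $h$ conjugates
$T$ by the isometry $\mathrm{Ad}\,h$, which preserves $\V$. This gives the
invariance.

Any linear form on $H_A$ extends to a linear form on $\V$ that vanishes on
$D\V$. By (\ref{dual}) this equals $\langle\alpha,\cdot\,\rangle$ for some
$\alpha\in\A$ satisfying $\langle T^{-1}\alpha-\alpha,\V\rangle=0$. Using
(\ref{dual}) again we find $T^{-1}\alpha-\alpha\in\V$, so $D\alpha\in Z_A$.
Hence $u\mapsto\Omega_A(u,\cdot\,)$ maps $H_A$ onto its full algebraic dual.
An element of the radical is then annihilated by all linear forms, so the map
is bijective. A vector space isomorphic to its algebraic dual is finite
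dimensional.

For a family, let $\delta$ be the exterior derivative in $s$, and consider the
matrix one-forms $\alpha=\delta h\,h^{-1}$, $\beta=T\alpha$ and
$u=A_s^{-1}\delta A_s=\beta-\alpha$. With $\Tr=\sum_z\Res_z\tr(\cdot)\theta$ we
have $\Omega=\frac12\Tr(\alpha\beta)$. From $\delta\alpha=\alpha^2$ and
$\delta\beta=\alpha\beta+\beta\alpha-\beta^2$, together with
$\Tr\beta^3=\Tr\alpha^3$, we obtain
\begin{equation}
\delta\Omega=\tfrac12\Tr(\alpha\beta^2-\alpha^2\beta)=-\tfrac16\Tr u^3 .
\end{equation}
This is zero by the residue theorem, since $u$ is rational. {\em Q.E.D.}

\bigskip
If a holomorphic family identifies the tangent spaces of its base with the
spaces $H_{A_s}$, then the base is a holomorphic symplectic manifold. Below we
work with $H_A$ itself and compute tangent maps over the dual numbers. In this
way no stability or genericity assumption is needed.

\section{Applications to irregular $q$-difference equations}

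In this section $X=\bP^1$, $(\sigma f)(z)=f(qz)$ with $0<|q|<1$, and
$\theta=dz/z$. We write $E=\bC^*/q^\bZ$, and $k$ for its function field.
The index $i$ takes the values $0$ and $\infty$. The matrix
$A\in GL_n(\bC(z))$ is arbitrary until subsection 3.4.

\subsection{Monodromy data and their two-form}

We use two known facts. The first is the existence of meromorphic solutions
\cite{Pra}: a $q$-difference system whose matrix is meromorphic and generically
invertible on $\bC^*$, or on a punctured disc around $i$, has a fundamental
matrix meromorphic there. Inhomogeneous systems then also have meromorphic
solutions. The short argument is recalled in appendix A.

The second is the slope filtration \cite{Sau,PR}. Let $K_i^c\subset K_i$ be the
field of convergent series. A finite-dimensional $K_0^c$-space with a bijective
$\sigma$-linear operator $T$ is {\em pure of slope} $d/e$, where $e>0$, if it
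has a $\bC\{z\}$-lattice $L$ with $T^eL=z^dL$. Every such space, pure or not,
has a unique $T$-stable flag $0=M_0\subset M_1\subset\cdots$ whose quotients are
pure with strictly increasing slopes. We apply this to $(K_0^c)^n$ with the
operator $A^{-1}\sigma$. At $\infty$ we do the same, using $1/z$ and the inverse
operator.

Let $\fp_i\subset\gl_n(K_i^c)$ be the stabilizer of the flag at $i$, let $\fn_i$
consist of the matrices that send each $M_j$ into $M_{j-1}$, and let
$\hat\fn_i=\fn_i\otimes K_i$. These spaces are $T$-stable and
$(\fp_i,\fn_i)=0$. We denote by $\Delta_i$ a small punctured disc around $i$,
which may be shrunk when necessary, on which $A$ and a frame adapted to the flag
are holomorphic and invertible.

The meromorphic vector solutions of (\ref{1.1}) on $\bC^*$ form an
$n$-dimensional $k$-space $W$. The local holomorphic solutions in $\Delta_i$
define a vector bundle $F_i$ on $E$. Since solutions can be continued by means
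of the equation, both bundles have $W$ as their space of meromorphic sections.
The slope filtration at $i$ induces a flag in $W$, that is, a filtration of
$F_i$ by subbundles. The {\em monodromy datum} of $A$ is the space $W$ with
these two bundles and two flags. The identity of $W$ plays the role of the
connection matrix, and the extension data of the filtered bundles are the
$q$-Stokes data \cite{PR,RSZ}. The {\em type} of the datum consists of the
isomorphism classes of the two graded bundles and the relative position of
$F_0$ and $F_\infty$ at each point of $E$.

Put $\E=\End_kW$ and $\B=\E\otimes_k\bA_E$, where $\bA_E$ is the ad\`ele ring of
$E$. The trace and $\theta$ give a scalar product $\langle\ ,\ \rangle_E$ on
$\B$. Let $\Lambda_i\subset\B$ be the product of the completed stalks of
$\End F_i$, let $\E_i\subset\E$ be the stabilizer of the $i$-th flag, and let
$\N_i\subset\B$ consist of the elements that send each step of this flag into
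the preceding one. Then
\begin{equation}
\langle\E,\E\rangle_E=\langle\Lambda_i,\Lambda_i\rangle_E
=\langle\N_i,\N_i\rangle_E=\langle\E_i,\N_i\rangle_E=0 .
\label{iso}\end{equation}

A first order deformation of the datum moves the stalks of $F_i$ by
$1+\varepsilon x_i$, with $x_i\in\B/\Lambda_i$, and the flags by
$1+\varepsilon y_i$, with $y_i\in\E/\E_i$. The relative position is preserved
precisely if $x_0$ and $x_\infty$ have a common representative $x$.
After applying $1-\varepsilon y_i$, the $i$-th flag is at rest and $F_i$ is
moved by $x-y_i$. This is a deformation of filtered bundles with constant graded
bundle precisely if $x-y_i\in\Lambda_i+\N_i+\E_i$, and the last summand can be
absorbed in $y_i$. The deformations of fixed type are therefore represented by
the triples
\begin{equation}
t=(x,y_0,y_\infty)\in\B\times\E\times\E,\qquad
x-y_i=\lambda_i+\nu_i,\quad\lambda_i\in\Lambda_i,\ \nu_i\in\N_i .
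\label{trip}\end{equation}
The trivial deformations are spanned by the triples $(y,y,y)$, $y\in\E$, and by
those triples (\ref{trip}) for which $x\in\Lambda_0\cap\Lambda_\infty$ and
$y_i\in\E_i$. We denote the quotient space by $H^\mon$, and define
\begin{equation}
\Omega^\mon(t,t'):=\langle y_0-y_\infty,x'\rangle_E
+\langle\nu_0,\lambda_0'\rangle_E-\langle\nu_\infty,\lambda_\infty'\rangle_E .
\label{Omon}\end{equation}
The last two terms are the contribution of the $q$-Stokes phenomenon.

Let us check that (\ref{Omon}) is an antisymmetric form on $H^\mon$. The
splittings in (\ref{trip}) are ambiguous by $\Lambda_i\cap\N_i$, which has no
effect by (\ref{iso}). We have
$2\langle\nu_i,\lambda_i\rangle_E=\langle x,x\rangle_E-2\langle x,y_i\rangle_E$,
whence $\Omega^\mon(t,t)=0$. The form clearly vanishes for $t=(y,y,y)$.
If $x\in\Lambda_0\cap\Lambda_\infty$ and $y_i\in\E_i$, then
\begin{equation}
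\langle y_i,x'\rangle_E+\langle\nu_i,\lambda_i'\rangle_E
=\langle y_i+\nu_i,\lambda_i'\rangle_E=\langle x-\lambda_i,\lambda_i'\rangle_E=0 ,
\end{equation}
so it vanishes on all trivial deformations.

For the calculations we realize these spaces on $\bC^*$. By a {\em local family}
we mean a family of formal Laurent series, one at each point of $\bC^*$, whose
poles have no accumulation point in $\bC^*$. Meromorphic functions are examples.
Conjugation by a fundamental matrix identifies $\E$ with the $T$-invariant
meromorphic matrices, and $\B$ with the $T$-invariant local families of
matrices. An element of $\B$ is determined by its components in a fundamental
annulus. It belongs to $\Lambda_i$ if it is regular on $\Delta_i$, and to $\N_i$
if it is $\fn_i$-valued there. The following statements are proved in
appendix A. The first two are standard, and the third is a variant of the
cohomological description of the $q$-Stokes data in \cite{PR,RSZ}.

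\bigskip\noindent
{\bf Lemma 2.} {\em
(a) $D$ is bijective on $\hat\fn_i$ and injective on $\gl_n(K_i^c)/\fp_i$.

\noindent
(b) If $\alpha\in\gl_n(K_i)$ and $D\alpha$ converges, then
$\alpha\in\gl_n(K_i^c)+\hat\fn_i$.

\noindent
(c) For any $\nu\in\N_i$ there is an $\fn_i$-valued meromorphic function $\eta$
on $\Delta_i$ such that $D\eta\in\fn_i$ and $\nu+\eta$ is regular on $\Delta_i$.}

\subsection{The monodromy map is symplectic}

We first compute the tangent map of the monodromy. Let $u=D\alpha\in Z_A$.
By lemma 2(b) we can write the components of $\alpha$ at $0$ and $\infty$ as
\begin{equation}
\alpha_i=\gamma_i+\hat\eta_i,\qquad\gamma_i\in\gl_n(K_i^c),\quad
\hat\eta_i\in\hat\fn_i .
\end{equation}
Then $\mu_i:=D\hat\eta_i=u-D\gamma_i$ converges and so lies in $\fn_i$, although
$\hat\eta_i$ diverges in general. Choose $\xi$ meromorphic on $\bC^*$, and
$\eta_i$ meromorphic and $\fn_i$-valued on $\Delta_i$, such that $D\xi=u$ and
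$D\eta_i=\mu_i$. The differences
\begin{equation}
x=\alpha-\xi,\qquad y_i=\gamma_i+\eta_i-\xi
\label{tan}\end{equation}
are $T$-invariant, and define elements of $\B$ and $\E$. They satisfy
(\ref{trip}), where on a fundamental annulus in $\Delta_i$
\begin{equation}
\lambda_i=\alpha-\gamma_i,\qquad\nu_i=-\eta_i .
\label{split}\end{equation}

The triple (\ref{tan}) is the variation of the monodromy datum. Indeed,
$1+\varepsilon\xi$ maps the solutions for $A$ onto those for
$A(1+\varepsilon u)$. Under this identification the deformed bundles have the
stalks $(1-\varepsilon\xi)O_z^n=(1+\varepsilon x)O_z^n$ for $z\in\Delta_i$,
since $\alpha$ is regular there. Moreover, $1+\varepsilon\gamma_i$ transforms
$A(1+\varepsilon\mu_i)$, which has the same slope filtration as $A$, into
$A(1+\varepsilon u)$. The flag is thus moved by $\gamma_i-\xi$, or equivalently
by $y_i$.

The class of (\ref{tan}) in $H^\mon$ is independent of the choices. Changing
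$\xi$ adds a triple $(y,y,y)$. Changing $\alpha$ on $\bC^*$ alters $x$ by an
element of $\Lambda_0\cap\Lambda_\infty$. Any two convergent $\gamma_i$ with
$u-D\gamma_i\in\fn_i$ differ by an element of $\fp_i$, by lemma 2(a), so the
remaining choices alter $y_i$ by an element of $\E_i$. For $\alpha\in\V$ we may
take $\xi=\gamma_i=\alpha$ and $\eta_i=0$, which gives the zero triple.

\bigskip\noindent
{\bf Theorem 3.} {\em For every $A\in GL_n(\bC(z))$, the tangent map
$H_A\to H^\mon$, $u\mapsto t$, of the Riemann--Hilbert--Birkhoff correspondence
is an isomorphism, and}
\begin{equation}
\Omega_A(u,u')=\Omega^\mon(t,t').
\label{main}\end{equation}

\medskip\noindent
{\bf Proof.} For a scalar local family $f$ put
\begin{equation}
S_r^R(f)=\sum_{r<|z|<R}\Res_zf\theta,\qquad S_r(f)=S_{|q|r}^r(f),
\end{equation}
and for a meromorphic $f$ put $I_r(f)=\frac1{2\pi\mathrm i}\oint_{|z|=r}f\theta$.
All radii are chosen so that the circles involved contain no poles. The residue
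theorem and the invariance of $\theta$ give
\begin{align}
&S_r^R(f)=I_R(f)-I_r(f),\quad I_r(\sigma f-f)=-S_r(f)
&&\text{for meromorphic }f,\label{R1}\\
&S_r^R(\sigma f-f)=S_r(f)-S_R(f)&&\text{for any }f.\label{R2}
\end{align}
For $a,b\in\B$ we have $\langle a,b\rangle_E=S_r(a,b)$. We shall also use the
identity
\begin{equation}
(a,Db)=(\sigma-1)(a,b)-(Da,Tb).
\label{parts}\end{equation}

Take radii $r_i$ such that the annuli $|q|r_i\leq|z|\leq r_i$ lie in $\Delta_i$.
Since $\alpha=\xi+x$ and $(x,u')=(\sigma-1)(x,\alpha')$, the points of $\bC^*$
contribute to $\langle\alpha,u'\rangle$ the amount
\[
S_{r_0}^{r_\infty}(\alpha,u')=I_{r_\infty}(\xi,u')-I_{r_0}(\xi,u')
+S_{r_0}(x,\alpha')-S_{r_\infty}(x,\alpha').
\]
Let CT denote the constant term of a Laurent series. The points $0$ and $\infty$
contribute $\mathrm{CT}(\alpha_0,u')$ and $-\mathrm{CT}(\alpha_\infty,u')$.
Therefore $\Omega_A(u,u')=\Phi_0-\Phi_\infty$ with
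\begin{equation}
\Phi_i=\mathrm{CT}(\alpha_i,u')-I_{r_i}(\xi,u')+S_{r_i}(x,\alpha').
\label{Phi}\end{equation}
We now fix $i$ and write $I=I_{r_i}$ and $S=S_{r_i}$.

The essential step is to exchange the divergent series $\hat\eta_i$ for the
function $\eta_i$. We have $u'=D\gamma_i'+\mu_i'$, and $\fn_i$ is isotropic.
Hence (\ref{parts}) yields
\[
(\hat\eta_i,u')=(\sigma-1)(\hat\eta_i,\gamma_i')-(\mu_i,T\gamma_i'),\qquad
(\eta_i,u')=(\sigma-1)(\eta_i,\gamma_i')-(\mu_i,T\gamma_i').
\]
The functional CT vanishes on the image of $\sigma-1$ and equals $I$ on
convergent series. We apply CT to the first relation and $I$ to the second.
By (\ref{R1}) this gives
\begin{equation}
\mathrm{CT}(\alpha_i,u')=I(\gamma_i+\eta_i,u')+S(\eta_i,\gamma_i').
\end{equation}
Consequently $\Phi_i=I(y_i,u')+S(\eta_i,\gamma_i')+S(x,\alpha')$. As $Dy_i=0$ and
$u'=D(\gamma_i'+\eta_i')$, equations (\ref{parts}) and (\ref{R1}) show that
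$I(y_i,u')=-S(y_i,\gamma_i'+\eta_i')$. On the annulus we may substitute
\[
\gamma_i'+\eta_i'=\alpha'-(x'-y_i'),\qquad\gamma_i'=\alpha'-\lambda_i',\qquad
\eta_i=-\nu_i ,
\]
according to (\ref{tan}) and (\ref{split}). The result is
\begin{equation}
\Phi_i=S(x-y_i-\nu_i,\alpha')+\langle y_i,x'-y_i'\rangle_E
+\langle\nu_i,\lambda_i'\rangle_E .
\end{equation}
The first term is $S(\lambda_i,\alpha')$, which vanishes because both arguments
are regular, and $\langle y_i,y_i'\rangle_E=0$. This proves (\ref{main}).
Since $\Omega_A$ is nondegenerate, the tangent map is injective.

To prove surjectivity, take any triple (\ref{trip}) and choose $\eta_i$ for
$\nu_i$ by lemma 2(c). By the Mittag-Leffler theorem there is a meromorphic
$\xi$ on $\bC^*$ for which $\gamma_i:=\xi+y_i-\eta_i$ is holomorphic in a
punctured neighbourhood of $i$, for both values of $i$. The negative powers of
$z$ in $\gamma_0$ sum to a function holomorphic on $\bP^1\setminus\{0\}$, and the
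positive powers in $\gamma_\infty$ sum to an entire function. After subtracting
these two functions from $\xi$, we have $\gamma_i\in\gl_n(K_i^c)$. Then
$u:=D\xi$ is rational, because it equals $D\gamma_i+D\eta_i$ near $i$.

Set $\alpha=x+\xi$ on $\bC^*$. Near $i$ this equals
$\lambda_i+(\nu_i+\eta_i)+\gamma_i$, so it has only finitely many poles.
Complete it to an ad\`ele by $\alpha_i=\gamma_i+\hat\eta_i$, where
$\hat\eta_i\in\hat\fn_i$ is the solution of $D\hat\eta_i=D\eta_i$ provided by
lemma 2(a). Then $u=D\alpha\in Z_A$, and (\ref{tan}) is the given triple.
{\em Q.E.D.}

\bigskip
In particular, $\Omega^\mon$ is nondegenerate, and it is closed along the
monodromy data of any family of fixed local type. For a symplectic form $\Omega$
we define the Hamiltonian vector $v_f$ by $\Omega(\,\cdot\,,v_f)=\delta f$, and
the Poisson bracket by $\{f,g\}=\delta f(v_g)$.

\subsection{The Poisson bracket of the $q$-Stokes data}

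Let $\bar\fn\subset\bar\fp\subset\End F_0$ be the subbundles that correspond to
$\fn_0\subset\fp_0$. The first order deformations of the filtered bundle $F_0$
form the space $H^1(E,\bar\fp)$, whose dual is $H^0(E,\End F_0/\bar\fn)$.
The Feigin--Odesskii bivector \cite{FO} is the composite
\begin{equation}
H^0(E,\End F_0/\bar\fn)\longrightarrow H^1(E,\bar\fn)
\longrightarrow H^1(E,\bar\fp),
\label{FO}\end{equation}
where the first arrow is the connecting homomorphism. In terms of ad\`eles, a
covector is represented by an element $\varphi\in\E$ of the form
$\varphi=\lambda+\nu$ with $\lambda\in\Lambda_0$ and $\nu\in\N_0$, and
(\ref{FO}) sends it to the class of $\nu$. This fixes our sign convention.

\bigskip\noindent
{\bf Proposition 4.} {\em For arbitrary slopes, the $q$-Stokes map, which
assigns to $A$ the filtered bundle $F_0$, carries the inverse of $\Omega_A$ into
the bivector (\ref{FO}). The same holds at $\infty$ with the opposite sign.}

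\bigskip\noindent
{\bf Proof.} A triple $t'$ deforms the filtered bundle $F_0$ by the class of
$\nu_0'$. So $\varphi$ pulls back to the linear form
$t'\mapsto\langle\varphi,\nu_0'\rangle_E=\langle\lambda,\nu_0'\rangle_E$.
By (\ref{Omon}) its Hamiltonian vector is $(0,-\varphi,0)$, and this triple
deforms $F_0$ by the class of $\nu$. At $\infty$ the Hamiltonian vector is
$(0,0,\varphi)$, which gives the class of $-\nu$. It remains to apply
theorem 3. {\em Q.E.D.}

\subsection{Recovering Sklyanin's bracket and Felder's $r$-matrix}

Consider the polynomial matrices of degree at most $m$. For functions invariant
under constant conjugation, the trigonometric Sklyanin bracket reads
\begin{equation}
\{A_1(z),A_2(w)\}=\rho(z/w)\,[\Pi,A_1(z)A_2(w)],\qquad
\rho(z)=\frac12\,\frac{z+1}{z-1}.
\label{Skl}\end{equation}
Here $A_1=A\otimes1$, $A_2=1\otimes A$, and $\Pi$ is the permutation. The
constant antisymmetric part of the trigonometric $r$-matrix drops out for such
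functions.

We call a polynomial matrix $A$ {\em non-resonant with integer slopes} if the
distinct nonzero roots of $\det A$ are distinct modulo $q^\bZ$, and
\begin{equation}
A=\sigma(h_i)\,C_iz^{-J_i}\,h_i^{-1},\qquad h_i\in GL_n(O_i),\quad i=0,\infty.
\label{nf}\end{equation}
Here $J_i$ is diagonal with nondecreasing integer entries, which are the slopes.
The matrix $C_i$ is constant, diagonal and invertible, and its entries belonging
to the same slope are distinct modulo $q^\bZ$.

We recall the meromorphic sums of the formal solutions \cite{Sau2,RSZ}. Let
\begin{equation}
\Theta(z)=\prod_{j\geq0}(1-q^jz)(1-q^{j+1}/z),\qquad
\Theta(qz)=-z^{-1}\Theta(z).
\end{equation}
Choose summation directions $c_i\in\bC^*$ such that all diagonal entries of
$\Gamma_i=(-c_i)^{-J_i}C_i$ are distinct modulo $q^\bZ$. By the slope filtration,
and since formal isomorphisms of pure modules converge (see appendix A), there
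is $G_i\in GL_n(K_i^c)$ for which $\sigma(G_i)^{-1}AG_i$ is block upper
triangular with block diagonal part $C_iz^{-J_i}$. If $G_i$ is replaced by
$G_i\Theta(z/c_i)^{J_i}$, the transformed matrix stays holomorphic on $\Delta_i$
and its block diagonal part becomes $\Gamma_i$. The other blocks can be removed
successively, in a unique way, by solving for Laurent coefficients. The divisors
that occur have the form $q^ja-b$, with $a\neq b$ entries of $\Gamma_i$, and are
bounded away from zero. We obtain
\begin{equation}
Y_i=G_i\,\Theta(z/c_i)^{J_i}\,U_i,\qquad\sigma Y_i=AY_i\Gamma_i^{-1},
\label{Yi}\end{equation}
where $U_i$ is block upper unipotent and holomorphic on $\Delta_i$. The matrix
$Y_i$ extends meromorphically to $\bC^*$, and is unique up to a constant diagonal
factor on the right. The connection matrix is $P=Y_\infty^{-1}Y_0$. The
$q$-Stokes data enter it through its singularities on the spirals $c_iq^\bZ$.

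By an {\em invariant function} of $P$ we mean a holomorphic function of finitely
many values $P(z_a)$ that is invariant under left and right multiplication of
$P$ by constant diagonal matrices. The points $z_a$ are required to differ,
modulo $q^\bZ$, from each other, from the $c_i$ and from the roots of $\det A$.
For $\Gamma=\mathrm{diag}(g_1,\ldots,g_n)$ define
\begin{equation}
r(\Gamma,z)=\Bigl(\frac{z\Theta'(z)}{\Theta(z)}-\frac12\Bigr)
\sum_je_{jj}\otimes e_{jj}
+\sum_{j\neq l}\frac{\Theta'(1)\,\Theta(zg_l/g_j)}{\Theta(z)\,\Theta(g_l/g_j)}\,
e_{jl}\otimes e_{lj}.
\label{Felder}\end{equation}
With $q=e^{2\pi\mathrm i\tau}$, $z=e^{2\pi\mathrm i\zeta}$ and
$\Gamma=e^{-\omega}$, this is Felder's $r$-matrix for $\gl_n$ in the
normalization $S^\tau(\omega,\zeta)$ of \cite{FP}.

\bigskip\noindent
{\bf Proposition 5.} {\em Let $A$ be non-resonant with integer slopes. Then the
Hamiltonian vectors of (\ref{Skl}) at $A$ preserve the local type, and the
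bracket (\ref{Skl}) of invariant functions of $P$ is given by}
\begin{equation}
\{P_1(z),P_2(w)\}=P_1(z)P_2(w)\,r(\Gamma_0,z/w)-r(\Gamma_\infty,z/w)\,P_1(z)P_2(w).
\label{PP}\end{equation}

\medskip\noindent
{\bf Proof.} We show that (\ref{Skl}) inverts $\Omega_A$ and that (\ref{PP})
inverts $\Omega^\mon$. The claim then follows from theorem 3.

Let $\cO\subset\A$ consist of the everywhere regular ad\`eles. On $\bP^1$ we have
$\A=\V+\cO$, so every class in $H_A$ has a representative $u'=D\alpha'$ with
$\alpha'\in\cO$. For these, $\delta A=Au'$ is a polynomial of degree at most $m$.
Any linear form on $H_A$ can therefore be written on such representatives as
$\sum_b(X_b,u'(w_b))$, with $m+1$ generic points $w_b$. It vanishes for constant
$\alpha'$, which means that $\sum_bX_b=\sum_bX_b^+$ for
$X_b^+=A(w_b)X_bA(w_b)^{-1}$. The Hamiltonian vector assigned by (\ref{Skl}) to
any covector with this property is
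\begin{equation}
u=A^{-1}\psi^+A-\psi,\qquad\psi=\sum_b\rho(z/w_b)X_b,\quad
\psi^+=\sum_b\rho(z/w_b)X_b^+ .
\end{equation}
Note that $u$ is regular at the $w_b$, and that $\psi^+(i)=\psi(i)$.

We construct $\alpha\in\cO$ with $D\alpha=u$. At a nonzero root of $\det A$ we
prescribe $\alpha=\psi$ and $\sigma\alpha=\psi^+$. On an orbit without roots we
prescribe $\alpha=0$ at one point. In both cases the equation propagates
$\alpha$ regularly along the orbit. Next let $\fm_i\subset\gl_n(O_i)$ consist of
the series vanishing at $i$. Then
\begin{equation}
D\fm_i=\fm_i+T\fm_i .
\label{mm}\end{equation}
It suffices to check this entry by entry for the normal form in (\ref{nf}).
Between different slopes one of $T^{\pm1}$ raises the order of vanishing, and a
geometric series applies. Between equal slopes $D$ multiplies each nonconstant
monomial by a nonzero number. Since $u-D\psi(i)\in\fm_i+T\fm_i$, we can choose
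$\alpha_i\in\psi(i)+\fm_i$. Thus $u\in Z_A$.

Now $\Omega_A(u,u')=\langle\alpha-\psi,u'\rangle$. At $i$ we have
$\alpha-\psi=A^{-1}(\sigma\alpha-\psi^+)A\in\fm_i\cap T\fm_i$, which pairs to zero
with $u'=T\alpha'-\alpha'$. At the nonzero roots $\alpha-\psi=0$. Only the poles
of $\psi$ remain, and they give $\Omega_A(u',u)=\sum_b(X_b,u'(w_b))$. So $u$ is
also the Hamiltonian vector with respect to $\Omega_A$.

We turn to the monodromy side. Let $\tilde\Lambda_i\subset\B$ be the isotropic
subspace of those $b$ for which $Y_i^{-1}bY_i$ is everywhere regular. On
$\Delta_i$ these are the conjugates of regular matrices by
$G_i\Theta(z/c_i)^{J_i}$. Conjugation by $\Theta(z/c_i)^{J_i}$ creates poles only
in the strictly upper blocks, and hence
\begin{equation}
\tilde\Lambda_i=(\tilde\Lambda_i\cap\Lambda_i)+(\tilde\Lambda_i\cap\N_i).
\label{til}\end{equation}
Call a triple (\ref{trip}) {\em adapted} if one can take
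$\nu_i\in\tilde\Lambda_i$. Any $u'\in Z_A$ gives an adapted triple. Indeed, we may
take $\delta G_i=\gamma_i'G_i$ in (\ref{Yi}), and then
$\delta Y_i\,Y_i^{-1}=\gamma_i'+\eta_i'$ with
$\eta_i'=Y_iU_i^{-1}\delta U_i\,Y_i^{-1}$. Using this $\eta_i'$ in (\ref{tan}) we
get an adapted $t'$, for which
\begin{equation}
P^{-1}\delta P=Y_0^{-1}(y_0'-y_\infty')Y_0 .
\label{dP}\end{equation}

For an invariant function $f$ write $\delta f=\sum_a(X_a,(P^{-1}\delta P)(z_a))$
and $X_a^+=P(z_a)X_aP(z_a)^{-1}$. Define
\[
\varphi_0(z)=\sum_a\tr_2\bigl(r(\Gamma_0,z/z_a)(1\otimes X_a)\bigr),\quad
\varphi_\infty(z)=\sum_a\tr_2\bigl(r(\Gamma_\infty,z/z_a)(1\otimes X_a^+)\bigr).
\]
The forms $\varphi_0\theta$ and $\varphi_\infty\theta$ have simple poles at $z_a$,
with residues $X_a$ and $X_a^+$. Under $z\mapsto qz$ the first coefficient in
(\ref{Felder}) decreases by $1$, and the others are multiplied by $g_j/g_l$.
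By the invariance of $f$, the matrices $\sum X_a$ and $\sum X_a^+$ have zero
diagonal. It follows that $\sigma\varphi_i=\Gamma_i\varphi_i\Gamma_i^{-1}$, that
is, $y_i:=Y_i\varphi_iY_i^{-1}\in\E$.

Let $x$ equal $y_0$ on the spirals $z_aq^\bZ$ and zero elsewhere. Then
$x-y_i\in\tilde\Lambda_i$, so $t_f=(x,y_0,y_\infty)$ is an adapted triple by
(\ref{til}). For any adapted $t'$ we have
$\langle\nu_i',\lambda_i\rangle_E=\langle\nu_i',x-y_i\rangle_E=0$. The four
lattices $\Lambda_i$, $\tilde\Lambda_i$ coincide at $z_a$, so
$Y_0^{-1}(y_0'-y_\infty')Y_0$ is regular there, and (\ref{Omon}) reduces to
\begin{equation}
\Omega^\mon(t',t_f)=\sum_a\bigl(X_a,\,(Y_0^{-1}(y_0'-y_\infty')Y_0)(z_a)\bigr).
\label{last}\end{equation}
In view of (\ref{dP}), $t_f$ is the Hamiltonian vector of $f$. Putting $t'=t_g$ in
(\ref{last}), we see that $\{f,g\}$ is the derivative of $f$ along
$\delta P=P\varphi_0-\varphi_\infty P$, with the $\varphi_i$ built from $g$.
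This is (\ref{PP}). {\em Q.E.D.}

\section{Application to elliptic difference equations}

Let $0<|p|,|q|<1$, and denote by $\sigma_p$ and $\sigma_q$ the corresponding
shifts. A $q$-difference equation on $E_p=\bC^*/p^\bZ$ is given by a
meromorphic, generically invertible matrix $A$ on $\bC^*$ with $\sigma_pA=A$.
Choose a meromorphic fundamental matrix $Y$, and define the monodromy $\check A$
by
\begin{equation}
A=\sigma_q(Y)\,Y^{-1},\qquad\check A=\sigma_p(Y)^{-1}\,Y .
\label{ell}\end{equation}
Then $\sigma_q\check A=\check A$, so $\check A$ defines a $p$-difference equation
on $E_q$, with fundamental matrix $Y^{-1}$. Replacing $Y$ by $gY\check g^{-1}$,
where $g$ is $p$-periodic and $\check g$ is $q$-periodic, subjects $A$ and
$\check A$ to gauge transformations. The resulting bijection between gauge
classes is the elliptic Riemann--Hilbert correspondence, in its birational form
(cf.\ \cite{Kri,Rai}). It respects local types: if an ad\`ele $h$ on $E_p$
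relates the equations with fundamental matrices $Y$ and $Y'$, then the ad\`ele
$Y'^{-1}hY$ on $E_q$ relates their monodromies. Theorem 1 applies on both
curves, with $\theta=dz/z$.

\bigskip\noindent
{\bf Theorem 6.} {\em For every $A$, the tangent map $H_A\to H_{\check A}$,
$u\mapsto\check u$, of the elliptic Riemann--Hilbert correspondence is an
isomorphism, and}
\begin{equation}
\Omega_A(u,u')=-\,\Omega_{\check A}(\check u,\check u').
\label{anti}\end{equation}

\medskip\noindent
{\bf Proof.} On local families of matrices consider the commuting operators
$D_q\xi=A^{-1}\sigma_q(\xi)A-\xi$ and $D_p\xi=\sigma_p\xi-\xi$. The ad\`eles on
$E_p$ are the local families annihilated by $D_p$. Conjugation by $Y$ identifies
the ad\`eles on $E_q$ with the local families annihilated by $D_q$, and it turns
the operator $D$ belonging to $\check A$ into $D_p$.

Let $u=D_q\alpha\in Z_A$, with $D_p\alpha=0$, and choose a meromorphic $\xi$ with
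$D_q\xi=u$. Then $(1+\varepsilon\xi)Y$ is a fundamental matrix for
$A(1+\varepsilon u)$, and (\ref{ell}) gives
\begin{equation}
v:=Y\check uY^{-1}=-D_p\xi .
\end{equation}
The local family $x=\alpha-\xi$ satisfies $D_qx=0$ and $D_px=v$, so
$\check u\in Z_{\check A}$. A different $\xi$ changes $\check u$ by an
infinitesimal gauge transformation. If $\alpha$ is meromorphic, the choice
$\xi=\alpha$ gives $\check u=0$. Hence the tangent map is well defined. The same
construction with $p$ and $q$ exchanged, and $Y^{-1}$ in place of $Y$, provides
its inverse.

Fix a generic radius $r$ and put $I=I_r$, $S_p=S_{|p|r}^r$ and $S_q=S_{|q|r}^r$.
Then $\Omega_A(u,u')=S_p(\alpha,u')$ and
$\Omega_{\check A}(\check u',\check u)=S_q(v,x')$. By (\ref{R1}) and (\ref{R2}),
\begin{equation}
S_p(f)=-I(\sigma_pf-f),\qquad S_q(f)=-I(\sigma_qf-f),\qquad
S_p(\sigma_qg-g)=S_q(\sigma_pg-g)
\end{equation}
for any meromorphic $f$ and any local family $g$. Using $D_pu'=0$ and $D_qv=0$,
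we obtain
\[
S_p(\xi,u')=I(v,u')=I\bigl((\sigma_q-1)(v,\xi')\bigr)=-S_q(v,\xi').
\]
Using $D_qx=0$ and $D_p\alpha'=0$, we obtain
\[
S_p(x,u')=S_p\bigl((\sigma_q-1)(x,\alpha')\bigr)
=S_q\bigl((\sigma_p-1)(x,\alpha')\bigr)=S_q(v,\alpha').
\]
The sum of these two equations is $S_p(\alpha,u')=S_q(v,x')$, which is
(\ref{anti}). {\em Q.E.D.}

\bigskip
The sign can be seen already for $n=1$ and $A=1$, with $p$ and $q$
multiplicatively independent. Let $\zeta_q=z\Theta'(z)/\Theta(z)$, so that
$\sigma_q\zeta_q=\zeta_q-1$, and define $\zeta_p$ likewise. For
$u=(\sigma_q-1)\zeta_p$ and $u'=1$ one has $\Omega_A(u,u')=1$. The choices
$\xi=\zeta_p$ and $\xi'=-\zeta_q$ give $\check u=1$ and
$\check u'=(\sigma_p-1)\zeta_q$. The two kinds of deformation are thus
interchanged, and $\Omega_{\check A}(\check u,\check u')=-1$.

\section{Conclusion}

We have extended the Cayley transform underlying the $r$-matrices of \cite{FP}
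from difference operators with constant coefficients to arbitrary ones, where it
becomes the symplectic form of theorem 1. Theorem 3 shows that the monodromy map
of any rational $q$-difference system with $0<|q|<1$ identifies this form with
(\ref{Omon}), whatever the slopes and resonances. Propositions 4 and 5 describe
the resulting brackets of the $q$-Stokes data and of the connection matrix.
Theorem 6 gives the analogous result for all difference equations with elliptic
coefficients.

The statements concern deformation spaces and families. We have not constructed
coarse moduli spaces, nor compared $\Omega_A$ with the Poisson structures of
\cite{Rai}. The explicit formula (\ref{PP}) was derived for non-resonant systems
with integer slopes and for invariant functions. It would be useful to have a
version for fractional slopes, and a framed version in which the exponents
$\Gamma_i$ are dynamical variables. Theorem 1 also covers the shift
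$z\mapsto z+1$ and the case $|q|=1$, but the monodromy theory is different there
and has not been treated in this paper.

\appendix
\section{Local analysis}

{\em Meromorphic solutions.} Take a circle $|z|=r$ on which the coefficient
matrix is holomorphic and invertible. Gluing the two boundary circles of
$|q|r\leq|z|\leq r$ by this matrix produces a holomorphic vector bundle on $E$.
It has a meromorphic frame, which the equation continues to a fundamental matrix
on the whole domain. For an inhomogeneous system $B\sigma\xi-\xi=u$, apply this
to the system $B\sigma\xi=\xi+cu$, $\sigma c=c$. Some solution has
$c\not\equiv0$, and then $\xi/c$ is as required.

\medskip
We now prove lemma 2. For (a) and (b) it is enough to consider $i=0$, since
passing to $1/z$ and $T^{-1}$ replaces $D$ by $-T^{-1}D$. The space
$\gl_n(K_0^c)$ has a $T$-stable filtration whose quotients are the spaces
$\mathrm{Hom}(M_l/M_{l-1},M_j/M_{j-1})$. These are pure, and their slope has the
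sign of $j-l$. Thus $\fn_0$ is an iterated extension of pure modules of negative
slope, $\fp_0/\fn_0$ has slope zero, and $\gl_n(K_0^c)/\fp_0$ is an iterated
extension of pure modules of positive slope.

\medskip\noindent
{\em Proof of (a).} On the formal completion of a pure module of slope
$d/e\neq0$, one of $T^{\pm e}$ raises the order in $z$. Hence $T^e-1$ is
bijective, and so is its factor $T-1$. Bijectivity passes to extensions.

\medskip\noindent
{\em Proof of (b).} We must show that in $\gl_n(K_0)/\hat\fn_0$ the convergence of
$D\alpha$ implies that of $\alpha$. This property passes to extensions, so
consider a pure module of slope $d/e\geq0$. In a basis of its lattice,
$T^e=B(z)\sigma^e$ with $B$ holomorphic at $0$, and $f=(T^e-1)\alpha$ converges.
Choose $N$ such that $|q|^{eN}\sup\|B\|<1$ on a small disc. After subtracting a
Laurent polynomial from $\alpha$, both $\alpha$ and $f$ are $O(z^N)$. The operator
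$T^e$ is a contraction for the norm $\sup\|z^{-N}\cdot\|$ on a small disc, so
$(T^e-1)\beta=f$ has a convergent solution $\beta=O(z^N)$. If $\alpha\neq\beta$,
the leading coefficient of $\alpha-\beta$ would be fixed by $q^{ej}B(0)$ for some
$j\geq N$. This matrix has norm less than $1$, so $\alpha=\beta$.

Applied to the homomorphisms between two pure modules of equal slope, the same
argument shows that formal isomorphisms between them converge. This was used in
subsection 3.4.

\medskip\noindent
{\em Proof of (c).} Let $\bar\fn\subset\End F_i$ be the subbundle corresponding to
$\fn_i$. Then
\begin{equation}
H^1(E,\bar\fn)=\N_i\big/\bigl((\N_i\cap\E)+(\N_i\cap\Lambda_i)\bigr).
\end{equation}
Fix a basis of $\fn_i$ that is a holomorphic frame on $\Delta_i$, and let $\mu$ run
over its combinations with Laurent polynomial coefficients. For each $\mu$ choose
an $\fn_i$-valued meromorphic $\eta$ on $\Delta_i$ with $D\eta=\mu$. As $\mu$ is
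holomorphic, the principal parts of $\eta$ are $T$-invariant. They define a class
$[\eta]\in H^1(E,\bar\fn)$, which depends linearly on $\mu$.

By Serre duality, a linear form on $H^1(E,\bar\fn)$ is a holomorphic section $s$
of the dual bundle. It may be viewed as a holomorphic family of linear forms on
$\fn_i$ over $\Delta_i$ satisfying $s(T\eta)=\sigma(s(\eta))$. By (\ref{R1}), its
value on $[\eta]$ is
\begin{equation}
S_r(s(\eta))=-I_r(s(\mu)).
\end{equation}
If this vanishes for all $\mu$, then all Laurent coefficients of $s$ vanish.
The classes $[\eta]$ therefore exhaust the finite-dimensional space
$H^1(E,\bar\fn)$. Given $\nu\in\N_i$, choose $\eta$ so that $[\eta]$ is the class
of $-\nu$. After adding to $\eta$ a suitable element of $\N_i\cap\E$, which does
not change $D\eta$, the sum $\nu+\eta$ is regular on $\Delta_i$. {\em Q.E.D.}

\end{document}
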